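\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\BN}{BN}

\title{Classifying and stabilizing Seifert surfaces in the 4-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a knot on the boundary of a sufficiently twisted handlebody, we classify the Seifert surfaces in the handlebody up to smooth isotopy in $B^4$. Two of them are isotopic in $B^4$ exactly when they are related inside the handlebody by adding and removing tubes without exceeding their genus. In particular, distinct incompressible surfaces stay distinct. We also show that, for every knot of genus $g$, any two Seifert surfaces of equal genus become isotopic in $B^4$ after $2g$ stabilizations. This bound is sharp for every $g$, even among minimal genus surfaces that are topologically isotopic. The main step embeds a module of surfaces in the handlebody into the Khovanov homology of the twisted knot.
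\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Livingston \cite{Liv82} proved that Seifert surfaces of equal genus for the unknot become isotopic once their interiors are pushed into $B^4$, and he asked whether this holds for every knot. Hayden, Kim, Miller, Park, and Sundberg \cite{HKMPS} showed that it does not. Their examples leave a broader problem.

\begin{question*}
When are two Seifert surfaces for a knot isotopic in $B^4$, and how far from isotopic can they be?
\end{question*}

The known answers are of two kinds. For some knots, all Seifert surfaces of a given genus are isotopic in $B^4$. This holds smoothly for alternating knots \cite{KMY24} and topologically for knots with trivial Alexander polynomial \cite{CP23}. For other knots, particular surfaces have been told apart, using Seifert forms \cite{HKMPS,Feh23,AFMW} or cycles in Khovanov homology adapted to a diagram \cite{HKMPS}. We give a complete answer to the first half of the question for a large class of surfaces, and a sharp answer to the second half.

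A \emph{compression} of a Seifert surface $S$ is obtained by surgering $S$ along a disk and discarding any closed component. Write $S\sim_n S'$ if $S$ and $S'$ are joined by a sequence of isotopies, compressions and inverses of compressions in which every surface has genus at most $n$. To \emph{stabilize} a surface in $B^4$ is to take its connected sum with an unknotted torus. For $n\geq g(S)$, let $S^{(n)}\subset B^4$ be the result of pushing $S$ into $B^4$ and stabilizing it to genus $n$. Tubes on a pushed-in Seifert surface are trivial, so $S\sim_nS'$ implies that $S^{(n)}$ and $S'^{(n)}$ are isotopic. Our first theorem is a converse.

Let $H\subset S^3$ be a handlebody, and let $D_1,\dots,D_k$ be disks that cut it into a ball. Let $\tau_i\colon H\to H$ be the twist along $D_i$, which puts a right-handed full twist into the strands that cross $D_i$.

\begin{theorem}\label{thm:classify}
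Let $K\subset\partial H$ be a knot that is null-homologous in $H$. There is an integer $N_0$ such that the following holds whenever $\tau=\tau_1^{N_1}\cdots\tau_k^{N_k}$ with all $N_i\geq N_0$. For any $n$ and any Seifert surfaces $S,S'\subset H$ for $K$ of genus at most $n$, these are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\tau(S)^{(n)}$ and $\tau(S')^{(n)}$ are smoothly isotopic rel.\ boundary in $B^4$;
\item $\tau(S)^{(n)}$ and $\tau(S')^{(n)}$ induce the same map on Bar-Natan's version of Khovanov homology;
\item $S\sim_nS'$ in $H$.
\end{enumerate}
\end{theorem}

The handlebody may be knotted, and $N_0$ does not depend on $S$, $S'$ or $n$. For these surfaces, a smooth 4-dimensional isotopy problem is thus equivalent to a 3-dimensional one, and Khovanov homology is a complete invariant. It follows that the failure found in \cite{HKMPS} is the rule in a twisted handlebody.

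\begin{corollary}\label{cor:rigid}
In the setting of Theorem~\ref{thm:classify}, suppose that $S$ is incompressible in $H$. Then $\tau(S)$ and $\tau(S')$ are smoothly isotopic rel.\ boundary in $B^4$ if and only if $S$ and $S'$ are isotopic in $H$. Moreover, $\tau(S)$ is not a stabilization of any smooth surface in $B^4$.
\end{corollary}

The \emph{stabilization distance} between two surfaces of equal genus is the least number of stabilizations after which they are smoothly isotopic rel.\ boundary. Guth \cite{Gut22} found exotic disks in $B^4$ at arbitrarily large distance; see also \cite{Hay23,GHKP}. Those examples are not Seifert surfaces. The genus-1 pair of \cite{HKMPS} has distance one, and we know of no earlier pair of Seifert surfaces shown to have larger distance. We determine the largest possible distance in terms of the genus of the knot.

\begin{theorem}\label{thm:upper}
Let $K$ be any knot, and let $g$ be its genus. Any two Seifert surfaces of equal genus for $K$ become smoothly isotopic rel.\ boundary in $B^4$ after $2g$ stabilizations.
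\end{theorem}

The bound does not involve the genus of the surfaces. The case $g=0$ is Livingston's theorem for the unknot, and the bound cannot be improved for any other $g$.

\begin{theorem}\label{thm:sharp}
Let $g\geq1$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Infinitely many knots of genus $g$ bound two minimal genus Seifert surfaces that are topologically isotopic rel.\ boundary in $B^4$ and have stabilization distance exactly $2g$.
\item Infinitely many knots of genus $g$ bound two Seifert surfaces of genus $g+1$ that are topologically isotopic rel.\ boundary in $B^4$ and that, after fewer than $2g$ stabilizations, are not related by any diffeomorphism of $B^4$.
\end{enumerate}
\end{theorem}

Several ingredients come from earlier work. The idea that a long twist region approximates a projector onto tangles without through strands is due to Rozansky \cite{Roz10} and was developed in \cite{Wil21,MMSW}. Our model for the projector is a case of a construction of Hogancamp \cite{Hog20}. Skein modules of surfaces in 3-manifolds were introduced by Asaeda and Frohman \cite{AF07}. Kaiser \cite{Kai22} described them in terms of tubing between incompressible surfaces, and their relation to Khovanov's tangle invariants is studied in \cite{Rus09,HRW24}. We combine these ideas to compute, all at once, the cobordism maps of every Seifert surface in $H$. The proof of Theorem~\ref{thm:upper} is a quantitative form of the cut-and-paste arguments of \cite{ST88,Kak92}, which are also used in \cite{KMY24}. The 3-dimensional part of Theorem~\ref{thm:sharp} rests on \cite{Sch06,ST06}, and it is in the spirit of the lower bounds for stabilizations of Heegaard splittings in \cite{HTT09,Joh10,Bac13}.

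\subsection*{Organization}
In Section~\ref{sec:constructions} we construct sequences of tubings and compressions, prove Theorem~\ref{thm:upper}, and define a module of Seifert surfaces in a handlebody. In Section~\ref{sec:khovanov} we embed this module in Khovanov homology and deduce Theorem~\ref{thm:classify} and Corollary~\ref{cor:rigid}. In Section~\ref{sec:heegaard} we use Heegaard splittings of high distance to prove Theorem~\ref{thm:sharp}.

\subsection*{Conventions}
Everything is smooth unless it is called topological. Seifert surfaces are connected and oriented, and their isotopies in a 3-manifold fix the boundary. A Seifert surface in $H$ is properly embedded. A Seifert surface regarded in $B^4$ has had its interior pushed in. We write $\F=\Z_2$, and $|L|$ is the number of components of a link $L$.

\section{Constructions and upper bounds}\label{sec:constructions}

\subsection{Compressions.}
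We work either in $S^3$ or in a handlebody $H$ with $K\subset\partial H$. In both cases the complement of $K$ is irreducible. So a compression of $S$ along a curve that bounds a disk in $S$ is isotopic to $S$, and every other compression lowers the genus. We say that $S$ \emph{reduces} to $S'$ if $S'$ is obtained from $S$ by compressions and isotopies.

We will also meet surfaces $F$ with $\partial F=K$ that have closed components. The \emph{main component} of $F$ is the one containing $K$. Surgering $F$ along a disk either leaves the main component unchanged or replaces it with a compression.

\begin{lemma}[{\cite[Lemma 3.1]{KMY24}}]\label{lem:tube}
If $S'$ is a compression of $S$, then $S$ and $S'^{(g(S))}$ are isotopic rel.\ boundary in $B^4$. Consequently, if $S\sim_nS'$, then $S^{(n)}$ and $S'^{(n)}$ are isotopic rel.\ boundary.
\end{lemma}

The reason is that the complement of a pushed-in Seifert surface has cyclic fundamental group, so every tube on it is trivial \cite{Boy88}, and that a closed surface in $S^3$ is unknotted in $B^4$.

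\subsection{Surgery along a subsurface.}
Let $F\subset S^3$ be an oriented surface with boundary $K$, possibly with closed components. Let $Q$ be a compact, connected, orientable surface with $Q\cap F=\partial Q\neq\emptyset$, lying in the interior of $F$. Suppose that $Q$ approaches $F$ from the same side along all of $\partial Q$. Form $F_Q$ by deleting a neighborhood of $\partial Q$ from $F$ and gluing in two parallel copies of $Q$.

\begin{lemma}\label{lem:surgery}
The surface $F_Q$ is obtained from $F$ by attaching $1-\chi(Q)$ oriented tubes and then surgering along one disk.
\end{lemma}

\begin{proof}
Build $Q$ from a collar of $\partial Q$ by attaching $1-\chi(Q)$ 1-handles and a single 2-handle, and thicken this decomposition. Pushing $F$ across the thickened collar is an isotopy. Each thickened 1-handle adds a tube, with both ends on the same side of $F$. The thickened 2-handle is a surgery along a disk.
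\end{proof}

\begin{proposition}\label{prop:upper}
Let $S_0$ be a minimal genus Seifert surface for a knot $K$ of genus $g$. Then every Seifert surface $S$ for $K$ with $g(S)\leq n$ satisfies $S\sim_{n+2g}S_0$ in $S^3$.
\end{proposition}

\begin{proof}
Work in the exterior $E$ of $K$, with $\partial S$ and $\partial S_0$ disjoint and with $S$ transverse to $S_0$. We fix $n$ and induct on the number of curves in $S\cap S_0$.

Suppose first that $S\cap S_0=\emptyset$. Extend $S_0$ by an annulus in $\partial E$ running to $\partial S$, and push the result into the interior of $E$. This gives a copy $Q$ of $S_0$ whose boundary is a boundary-parallel curve in $S$. The main component of $S_Q$ is isotopic to $S_0$. Since $1-\chi(Q)=2g$, Lemma~\ref{lem:surgery} gives $S\sim_{n+2g}S_0$.

Next suppose that some curve of $S\cap S_0$ bounds a disk in $S_0$. Compressing $S$ along an innermost such disk removes at least one curve and does not raise the genus, so the induction applies.

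We may therefore assume that $S\cap S_0$ is nonempty and that none of its curves bounds a disk in $S_0$. Since $S_0$ is incompressible, none bounds a disk in $S$ either. Thus the curves cut both surfaces into \emph{pieces} with $\chi\leq0$. Any surface assembled from copies of these pieces has no sphere components. The Euler characteristic of its main component is therefore at least that of the whole surface.

The surfaces $S$ and $S_0$ are homologous in $(E,\partial E)$. So there is a locally constant function $u\colon E\setminus(S\cup S_0)\to\Z$ that increases by one across $S$ and decreases by one across $S_0$, crossing in the positive normal direction. Normalize $u$ to take the values $0$ and $1$ on $\partial E$. Around an intersection curve, $u$ takes three consecutive values. After possibly reversing both normal directions and replacing $u$ with $1-u$, we may assume that $\max u\geq2$.

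Let $W$ be the closure of the set on which $u$ is maximal. It misses $\partial E$, and it occupies at most one of the four quadrants around each intersection curve. Hence $\partial W=P\cup Q$, where $P\subset S$ and $Q\subset S_0$ are unions of disjoint pieces and $P\cap Q=\partial P=\partial Q\neq\emptyset$. The region $W$ lies on the positive side of $P$ and on the negative side of $Q$. So $(S_0\setminus Q)\cup P$ and $(S\setminus P)\cup Q$ are embedded oriented surfaces. Comparing the main component of the first with $S_0$, minimality of the genus gives
\[
\chi(S_0)-\chi(Q)+\chi(P)\leq\chi(S_0),\qquad\text{that is,}\qquad\chi(P)\leq\chi(Q).
\]
Let $S'$ be the main component of the second surface, with $Q$ pushed slightly out of $W$. Then $\chi(S')\geq\chi(S)-\chi(P)+\chi(Q)\geq\chi(S)$, and $S'$ meets $S_0$ in fewer curves than $S$ does. By induction, it remains to show that $S\sim_{n+2g}S'$.

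Let $Q_1,\dots,Q_s$ be the components of $Q$. Set $F_0=S$ and $F_j=(F_{j-1})_{Q_j}$. The surface $F_s$ is the disjoint union of a copy of $\partial W$ and a copy of $(S\setminus P)\cup Q$, so its main component is $S'$. Each $F_j$ is assembled from pieces, and
\[
\chi(F_j)=\chi(S)+2\chi(Q_1\cup\dots\cup Q_j)\geq\chi(S)+2\chi(S_0).
\]
Pass from $F_{j-1}$ to $F_j$ as in Lemma~\ref{lem:surgery}. Attaching tubes creates no spheres, and every intermediate surface has Euler characteristic at least
\[
\chi(F_j)-2\geq\chi(S)+2\chi(S_0)-2=\chi(S)-4g.
\]
So its main component has genus at most $g(S)+2g$. The main components form the required sequence from $S$ to $S'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
If $S$ and $S'$ have genus $n$, then $S\sim_{n+2g}S_0\sim_{n+2g}S'$ by Proposition~\ref{prop:upper}. Now apply Lemma~\ref{lem:tube}.
\end{proof}

\subsection{Seifert surfaces in a handlebody.}\label{subsec:module}
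Let $H$, $D_1,\dots,D_k$ and $K$ be as in Theorem~\ref{thm:classify}. Define $\Sk$ to be the $\F[h]$-module with one generator $\langle S\rangle$ for each isotopy class of Seifert surface for $K$ in $H$, and with relations
\[
\langle S\rangle=h^{g(S)-g(S')}\langle S'\rangle\qquad\text{whenever $S'$ is a compression of $S$.}
\]
Grade $\Sk$ by giving $h^j\langle S\rangle$ the degree $j+g(S)$. The degree $n$ part is spanned over $\F$ by the elements $h^{n-g(S)}\langle S\rangle$ with $g(S)\leq n$, and each relation in that degree identifies two of them. This proves the following.

\begin{lemma}\label{lem:basis}
The degree $n$ part of $\Sk$ has a basis over $\F$ indexed by the $\sim_n$-classes of Seifert surfaces of genus at most $n$ in $H$. The class of $S$ corresponds to $h^{n-g(S)}\langle S\rangle$.\qed
\end{lemma}

Isotope the disks so that each $\partial D_i$ meets $K$ transversely in $2m_i>0$ points. Since $K$ is null-homologous in $H$, there are $m_i$ points of each sign. A \emph{state} is a tuple $a=(a_1,\dots,a_k)$, where $a_i$ is a system of disjoint arcs in $D_i$ joining these points in pairs. Up to isotopy, there is a unique surface $S_a$ with boundary $K$ that meets each $D_i$ in $a_i$ and meets the complementary ball in disks, each of which abuts $K$. It is connected, because $K$ is. It is orientable exactly when every arc of $a$ joins points of opposite sign. In that case we call $a$ \emph{oriented}.

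Suppose that two states $a$ and $b$ agree except possibly in position $i$. Replace $D_i$ with two parallel copies. Let $S^i_{a,b}$ be the surface that meets these copies in $a_i$ and $b_i$, meets each other $D_j$ in $a_j$, and meets the two complementary balls in disks. It is a Seifert surface when $a$ and $b$ are both oriented.

\begin{lemma}\label{lem:states}
Every Seifert surface in $H$ reduces to $S_a$ for some oriented state $a$. If $a$ and $b$ are oriented, then $S^i_{a,b}$ reduces both to $S_a$ and to $S_b$.
\end{lemma}

\begin{proof}
Compress a Seifert surface along innermost disks in the $D_i$ until it meets them only in arcs. These arcs form an oriented state $a$. A connected incompressible surface with boundary in a ball is a disk, so further compressions in the complementary ball produce $S_a$. For the second claim, apply this last step to $S^i_{a,b}$, cutting $H$ along either one of the two copies of $D_i$.
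\end{proof}

\section{Obstructions from Khovanov homology}\label{sec:khovanov}

\subsection{Preliminaries.}
We use the version of Khovanov homology over $\F[h]$ from \cite[\S9.3]{BN05}. It is defined by the Frobenius algebra $A=\F[h][x]/(x^2+hx)$, with
\[
\Delta(1)=1\otimes x+x\otimes1+h\,1\otimes1,\qquad\epsilon(1)=0,\qquad\epsilon(x)=1.
\]
Write $\BN(L)$ for the homology of an oriented link $L$, and $\BN^0(L)$ for its part in homological degree zero. If $L$ is an unlink, then $\BN(L)=\BN^0(L)\cong A^{\otimes|L|}$.

An oriented cobordism $F$ in $\mathbb R^3\times[0,1]$ induces a map $\BN(F)$ of quantum degree $\chi(F)$, which is invariant under isotopy rel.\ boundary \cite{Jac04,BN05}. Deleting a small half-ball around a point of $S^3\setminus K$ turns a surface $F\subset B^4$ with boundary $K$ into a cobordism from $\emptyset$ to $K$. The induced map is determined by the class
\[
[F]=\BN(F)(1)\in\BN^0(K),
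\]
which is invariant under isotopy rel.\ boundary in $B^4$. Multiplication in $A$ sends $\Delta(1)$ to $h$, so stabilizing $F$ multiplies $[F]$ by $h$.

We also need Lee's generators. Once $h$ is inverted, $x/h$ and $1+x/h$ are orthogonal idempotents, and $h^{-1}\BN(L)$ is free over $\F[h^{\pm1}]$ on canonical generators indexed by the orientations of $L$ \cite{Lee05,Tur06}. Rasmussen's computation \cite[\S4]{Ras10} shows how births, saddles and Reidemeister moves act on them. The generator of an orientation is sent to a sum with one term for each extension of that orientation over the cobordism. Each term is a unit multiple of the generator of the orientation induced on the other end. In our setting the units are the powers of $h$.

For an oriented link $L$, let
\[
\lambda_L\colon\BN(L)\to\F[h^{\pm1}]
\]
take the coefficient of the generator of the given orientation. We rescale $\lambda_L$ by a power of $h$ so that it has quantum degree $-|L|$, where $h$ has degree $-2$.

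\begin{lemma}\label{lem:lee}
Let $F$ be a cobordism from $L$ to an oriented link $L'$, composed of births, saddles and isotopies.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If the orientation of $L'$ extends over $F$, and $L$ is given the induced orientation, then $\lambda_{L'}\circ\BN(F)=h^{(|L'|-|L|-\chi(F))/2}\,\lambda_L$.
\item If $F$ consists of saddles in a diagram and the orientation of $L'$ does not extend over $F$, then the saddle map followed by $\lambda_{L'}$ is zero.
\item If $L$ is an unlink, then $\lambda_L$ takes values in $\F[h]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every component of $F$ meets $L'$, so the orientation of $L'$ has at most one extension over $F$. This gives (ii). It also gives (i) up to a power of $h$, which is then fixed by the quantum grading. By (i), it suffices to check (iii) on a crossingless diagram. There $\lambda_L$ is a ring homomorphism $A^{\otimes|L|}\to\F[h]$ that sends each variable $x$ to $0$ or to $h$.
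\end{proof}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:split}
There is an integer $N_0$ such that, if all $N_i\geq N_0$, then the homomorphism
\[
\Psi\colon\Sk\to\BN^0(\tau(K)),\qquad\Psi\langle S\rangle=[\tau(S)],
\]
has an $\F[h]$-linear left inverse $\Theta$.
\end{theorem}

The map $\Psi$ is well defined by Lemma~\ref{lem:tube}, since stabilization acts by $h$.

\subsection{Full twists.}
We work in Bar-Natan's category of crossingless tangles and cobordisms \cite{BN05}, over $\F$, and we ignore quantum grading shifts. Tangles have endpoints on the left and on the right, and they are composed by juxtaposition. A \emph{through strand} is an arc joining the two sides.

Fix $m\geq1$, and let $\one$ be the identity tangle on $2m$ strands. Regard a crossingless matching $a$ of $2m$ points as a tangle with all endpoints on the left, and let $\bar a$ be its reflection. There is a cobordism $a\bar a\to\one$ consisting of $m$ saddles, each joining an arc to its reflection. Summing over all matchings gives
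\[
\varepsilon\colon Z\to\one,\qquad Z=\bigoplus_aa\bar a.
\]
Define complexes
\[
\bP=(\cdots\to Z^3\to Z^2\to Z),\qquad\bQ=(\cdots\to Z^2\to Z\to\one),
\]
each with its last term in degree zero. The differential on $Z^r$ is the sum of the $r$ maps that apply $\varepsilon$ to one factor. Then $\varepsilon$ defines a chain map $\bP\to\one$ whose cone is $\bQ$.

\begin{lemma}\label{lem:kill}
If $X$ is a crossingless tangle with no through strands, then $X\bQ$ is contractible.
\end{lemma}

\begin{proof}
Write $X=X'\bar b$ for a matching $b$. The object $XZ$ has the summand $X'(\bar bb)\bar b$, in which $\bar bb$ consists of $m$ circles. Let $s\colon X\to XZ$ be the birth of these circles. The births cancel the saddles of $\varepsilon$, so $(X\varepsilon)\circ s$ is the identity of $X$. The maps $sZ^r\colon XZ^r\to XZ^{r+1}$ then form a contraction.
\end{proof}

Let $T_j$ be the complex of the right-handed full twist on $2j$ strands, with $j$ strands oriented each way. This tangle has $2j^2$ negative crossings and $2j(j-1)$ positive ones, so $T_j$ does not depend on which strands point which way. The all-zero resolution is the identity tangle, and it lies in degree $-2j^2$. Every other resolution has fewer than $2j$ through strands and lies in degree at most $2j(j-1)$. The next lemma is a crude version of Rozansky's estimates \cite{Roz10}.

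\begin{lemma}\label{lem:twist}
Let $c_m=m(2m^2+2)$. For every $N\geq0$, the complexes $T_m^N$ and $T_m^N\bP$ are homotopy equivalent to complexes supported in degrees at most $c_m$. The complex $T_m^N\bQ$ is homotopy equivalent to a complex supported in degrees at most $c_m-2N$.
\end{lemma}

\begin{proof}
Give a crossingless tangle $X$ with $2j$ through strands, placed in degree $d$, the \emph{weight} $d+(2m^2+2)j$. Factor $X=X'X''$, where $X'$ has $2m$ left endpoints, has $2j$ right endpoints that all lie on through strands, and has no circles. Orient the $2m$ strands alternately. Sliding $X'$ through the full twist is an isotopy of oriented tangles, so
\[
T_mX\simeq X'T_jX''
\]
with no shift in homological degree. If $j=0$, the right side is $X$. If $j>0$, one term on the right side is $X$ in degree $d-2j^2$. All the other terms have at most $2j-2$ through strands and degree at most $d+2m^2$. So when $j>0$, every term has weight at least two less than the weight of $X$.

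A bounded complex is an iterated cone of its terms. After applying $T_m$ to such a complex, we may therefore replace each term $T_mX$ with $X'T_jX''$ without changing the homotopy type. Start with $\one$, which has weight $c_m$, and do this $N$ times. We obtain a bounded complex equivalent to $T_m^N$ in which every term has weight at most $c_m$, and every term with a through strand has weight at most $c_m-2N$.

The degree of a term is at most its weight, and $\bP$ and $\bQ$ lie in degrees at most zero. This proves the first two claims. For the last, Lemma~\ref{lem:kill} lets us discard $X\bQ$ for each term $X$ without through strands.
\end{proof}

\subsection{A presentation in degree zero.}
For each $i$, choose a thin rectangle $\Pi_i\subset\partial H$ along an arc of $\partial D_i$, so that $K$ crosses $\Pi_i$ from left to right or back in $2m_i$ parallel arcs containing all of $K\cap D_i$. This identifies arc systems in $D_i$ with crossingless matchings. Take $\tau_i$ to be supported near a parallel copy of $D_i$ just to the left of $\Pi_i$.

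After an isotopy of $S^3$, we can choose a diagram of $K$ in which each $\Pi_i$ lies flat, with no strands passing over or under it. A diagram of $\tau(K)$ is then obtained by inserting $N_i$ full twists just to the left of each $\Pi_i$. Let $c$ be the number of crossings outside these twist regions; it does not depend on the $N_i$.

Given crossingless tangles $X_1,\dots,X_k$, let $L(X_1,\dots,X_k)\subset\partial H$ be the link obtained from $\tau(K)$ by replacing the strands in each $\Pi_i$ with $X_i$. Its diagram has the same crossings as that of $\tau(K)$. Let $C(X_1,\dots,X_k)$ be its Khovanov complex over $\F[h]$, with the homological grading shifted by the number of negative crossings of $\tau(K)$. This construction extends to complexes of tangles $X_i$, and $C(\one,\dots,\one)$ computes $\BN(\tau(K))$.

\begin{lemma}\label{lem:unlink}
If no $X_i$ has a through strand, then $L=L(X_1,\dots,X_k)$ is an unlink. For any orientation of $L$, the complex $C(X_1,\dots,X_k)$ computes $\BN(L)$ with its usual homological grading. In particular, its homology is concentrated in degree zero.
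\end{lemma}

\begin{proof}
The link $L$ misses a system of disks isotopic to the $D_i$. So it lies on the boundary of a ball in $H$, and it is an unlink. It remains to show that the diagrams of $L$ and $\tau(K)$ have the same writhe, since they then have the same number of negative crossings.

Let $\Gamma$ be either link, and let $\Gamma^+$ be its push-off along $\partial H$. The total linking number of $\Gamma$ with $\Gamma^+$ is zero, because $\Gamma$ is null-homologous in $H$ and $\Gamma^+$ can be pushed out of $H$. This linking number is the writhe plus the twisting of $\Gamma^+$ around $\Gamma$ in the diagram. The twisting does not depend on orientations, and it all occurs outside the rectangles, where the two links agree.
\end{proof}

For a state $a$, let $L_a=L(a_1\bar a_1,\dots,a_k\bar a_k)$. For states $a$ and $b$ that agree except possibly in position $i$, let $L^i_{a,b}$ be obtained from $L_a$ by placing $a_i\bar a_i\,b_i\bar b_i$ in $\Pi_i$. Applying $\varepsilon$ to the second or to the first factor gives saddle maps
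\[
d'\colon\BN(L^i_{a,b})\to\BN(L_a),\qquad d''\colon\BN(L^i_{a,b})\to\BN(L_b).
\]

\begin{proposition}\label{prop:presentation}
Let $N_0$ be an integer with $2N_0\geq c+c_{m_1}+\dots+c_{m_k}+2$. If all $N_i\geq N_0$, then there is an exact sequence
\[
\bigoplus_{i,a,b}\BN(L^i_{a,b})\xrightarrow{\ d'+d''\ }\bigoplus_a\BN(L_a)\xrightarrow{\ \varepsilon\ }\BN^0(\tau(K))\longrightarrow0,
\]
where $\varepsilon$ is induced by the saddles from each $L_a$ to $\tau(K)$.
\end{proposition}

\begin{proof}
Consider the chain map $C(\bP,\dots,\bP)\to C(\one,\dots,\one)$ given by $\varepsilon$ in every rectangle. It is a composite of $k$ maps, and the cone of the $i$-th is $C(\bP,\dots,\bP,\bQ,\one,\dots,\one)$ with $\bQ$ in position $i$. This cone is the planar composition of a fixed tangle with $c$ crossings, the complex $T_{m_i}^{N_i}\bQ$, and complexes $T_{m_j}^{N_j}\bP$ or $T_{m_j}^{N_j}$ for $j\neq i$. By Lemma~\ref{lem:twist}, it is equivalent to a complex in degrees at most
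\[
c+c_{m_1}+\dots+c_{m_k}-2N_i\leq-2.
\]
So each of the $k$ maps induces an isomorphism on homology in degree zero.

Now $C(\bP,\dots,\bP)$ is the total complex of a double complex. Its column $-p$ is the sum of the complexes $C(Z^{r_1},\dots,Z^{r_k})$ with $r_i\geq1$ and $\sum(r_i-1)=p$. The columns are supported in a common bounded range of degrees, and by Lemma~\ref{lem:unlink} each has homology only in degree zero. Hence the degree zero homology of the total complex is the cokernel of the map from the homology of column $-1$ to the homology of column $0$. That map is $d'+d''$.
\end{proof}

\subsection{The classification.}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Take $N_0$ as in Proposition~\ref{prop:presentation}. If $a$ is an oriented state, then $L_a$ inherits an orientation from $\tau(K)$. Define a homomorphism $\Theta\colon\bigoplus_a\BN(L_a)\to\Sk$ on the summand $\BN(L_a)$ by
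\[
\Theta(y)=\begin{cases}\lambda_{L_a}(y)\,\langle S_a\rangle&\text{if $a$ is oriented,}\\0&\text{otherwise.}\end{cases}
\]
This makes sense by Lemma~\ref{lem:lee}(iii). We claim that $\Theta(d'y)=\Theta(d''y)$ for every $y\in\BN(L^i_{a,b})$.

Suppose that $a$ and $b$ are both oriented. The surface $\tau(S_a)$ is the union of disjoint disks bounded by $L_a$ and the saddles from $L_a$ to $\tau(K)$, placed in a collar of $\partial H$. The surface $\tau(S^i_{a,b})$ is built in the same way from $L^i_{a,b}$. Therefore
\[
\chi(S_a)=|L_a|-\textstyle\sum_jm_j,\qquad\chi(S^i_{a,b})=|L^i_{a,b}|-m_i-\sum_jm_j.
\]
The map $d'$ consists of $m_i$ oriented saddles, so the exponent in Lemma~\ref{lem:lee}(i) is
\[
\tfrac12\big(|L_a|-|L^i_{a,b}|+m_i\big)=g(S^i_{a,b})-g(S_a).
\]
Since $S^i_{a,b}$ reduces to $S_a$ by Lemma~\ref{lem:states}, we obtain
\[
\Theta(d'y)=\lambda_{L^i_{a,b}}(y)\,h^{g(S^i_{a,b})-g(S_a)}\langle S_a\rangle=\lambda_{L^i_{a,b}}(y)\,\langle S^i_{a,b}\rangle.
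\]
The same computation gives the same value for $\Theta(d''y)$.

Suppose instead that $a$ and $b$ are not both oriented. If $a$ is not oriented, then $\Theta(d'y)=0$ by definition. If $a$ is oriented and $b$ is not, then some arc of $b_i$ joins two strands that point the same way. The orientation of $L_a$ then fails to extend over the saddles of $d'$, and $\Theta(d'y)=0$ by Lemma~\ref{lem:lee}(ii). Symmetrically, $\Theta(d''y)=0$. This proves the claim.

By Proposition~\ref{prop:presentation}, $\Theta$ descends to a homomorphism $\BN^0(\tau(K))\to\Sk$. For an oriented state $a$, let $\delta_a\in\BN(L_a)$ be the class of the disjoint disks bounded by $L_a$. Functoriality gives $\varepsilon(\delta_a)=[\tau(S_a)]$, and Lemma~\ref{lem:lee}(i) gives $\lambda_{L_a}(\delta_a)=1$. Hence $\Theta\Psi\langle S_a\rangle=\langle S_a\rangle$. The elements $\langle S_a\rangle$ generate $\Sk$ by Lemma~\ref{lem:states}, so $\Theta\Psi$ is the identity.
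\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classify}]
Lemma~\ref{lem:tube} shows that (c) implies (a), and functoriality shows that (a) implies (b). If (b) holds, then $h^{n-g(S)}[\tau(S)]=h^{n-g(S')}[\tau(S')]$. Applying $\Theta$ gives $h^{n-g(S)}\langle S\rangle=h^{n-g(S')}\langle S'\rangle$, which is (c) by Lemma~\ref{lem:basis}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
Let $n=g(S)$. Every compression of $S$ is isotopic to $S$, and so is every surface of genus at most $n$ that compresses to $S$. Thus the $\sim_n$-class of $S$ is its isotopy class, and the first claim follows from Theorem~\ref{thm:classify}.

If $\tau(S)$ were a stabilization, then $[\tau(S)]$ would be divisible by $h$, and so would $\langle S\rangle=\Theta[\tau(S)]$. But the multiples of $h$ in the degree $n$ part of $\Sk$ are spanned by the $\sim_n$-classes that contain a surface of genus less than $n$. This contradicts Lemma~\ref{lem:basis}.
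\end{proof}

\section{Obstructions from Heegaard splittings}\label{sec:heegaard}

Fix integers $1\leq g\leq g'$, and set $n_0=2g+g'$. Let $H\subset S^3$ be a handlebody of genus $g+g'$. We consider curves $K$ that separate $\partial H$ into a surface $R_0$ of genus $g$ and a surface $R_1$ of genus $g'$. Pushing their interiors into $H$ makes $R_0$ and $R_1$ into Seifert surfaces for $K$ in $H$. Let $\D$ be the set of essential curves in $\partial H$ that bound disks in $H$, and let $d$ denote distance in the curve complex.

\subsection{A lower bound in the handlebody.}
The distance $d(G)$ of a Heegaard surface $G$ is the distance between the sets of curves that bound essential disks on its two sides \cite{Hem01}. We use two results about it.

\begin{theorem}\label{thm:distance}
Let $G$ be a Heegaard surface for a compact orientable 3-manifold $M$.
\begin{enumerate}[label=\textup{(\roman*)}]
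\item \textup{(\cite{Har02}, \cite[Theorem 3.1]{Sch06})} If $F\subset M$ is a connected essential surface, possibly a sphere or a disk, then $d(G)\leq2-\chi(F)$.
\item \textup{(\cite{ST06})} If $M$ is irreducible and $F$ is a Heegaard surface with $d(G)>2g(F)$, then $F$ is isotopic to a surface obtained from $G$ by stabilizations and boundary-stabilizations.
\end{enumerate}
\end{theorem}

In (ii), a stabilization is the usual one for Heegaard splittings, and it preserves the partition of the components of $\partial M$ between the two sides. A boundary-stabilization moves one component of $\partial M$ to the other side, and it raises the genus by the genus of that component.

\begin{proposition}\label{prop:type}
Suppose that $d(K,\D)>2n_0$. Then each Seifert surface in $H$ of genus less than $n_0$ can be assigned a \emph{type}, $0$ or $1$, so that isotopy and compression preserve the type, $R_i$ has type $i$, and every surface of type $1$ has genus at least $g'$.
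\end{proposition}

\begin{proof}
Attach a 2-handle to $H$ along $K$. The resulting manifold $M$ has boundary components $\partial_0M$ and $\partial_1M$, of genus $g$ and $g'$. A pushed-in copy $G$ of $\partial H$ is a Heegaard surface with all of $\partial M$ on one side. The only essential disk on that side is bounded by $K$, so $d(G)=d(K,\D)>2n_0$. By Theorem~\ref{thm:distance}(i), $M$ is irreducible, its boundary is incompressible, and it is not a product of a surface with an interval. Moreover, every closed incompressible surface of genus less than $n_0$ is parallel to a boundary component.

The group $H_2(M;\F)\cong\F$ is generated by $\partial_0M$. So every closed connected surface in $M$ separates, and it is nonzero in homology exactly when it separates $\partial_0M$ from $\partial_1M$. Call such a surface a \emph{barrier}. A barrier cannot lie in a ball or be a sphere. If we surger a barrier $F$ along a disk $D$, then exactly one component $F_D$ of the result is a barrier. It is isotopic to $F$ if $\partial D$ is inessential in $F$, and it has smaller genus otherwise. Say that $F$ \emph{reaches} $\partial_iM$ if a sequence of these moves takes $F$ to a surface parallel to $\partial_iM$. Every barrier of genus less than $n_0$ reaches at least one boundary component.

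We claim that it reaches only one. If not, let $F$ be a barrier of least genus that reaches both, so that $g(F)<n_0$. Since $M$ is not a product, $F$ is not parallel to both boundary components. It is therefore compressible, and so it is parallel to neither. For each compressing disk $D$, the barrier $F_D$ reaches a unique boundary component $\partial_{t(D)}M$, and both values of $t(D)$ occur.

If $D$ and $D'$ are disjoint, then surgery along both produces a barrier that is obtained from each of $F_D$ and $F_{D'}$ by at most one move. Hence $t(D)=t(D')$. By the usual outermost arc surgery, any two compressing disks on the same side of $F$ are joined by a sequence of compressing disks in which consecutive disks are disjoint. So $t$ is constant on each side of $F$. It follows that $F$ compresses to both sides, that $t$ takes different values on the two sides, and that disks on opposite sides always intersect.

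Let $X_i$ be the side of $F$ that contains $\partial_iM$. Compress $F$ maximally into $X_i$, discard any spheres, and call the result $F_i$. Because disks on opposite sides of $F$ always intersect, $F_0$ and $F_1$ are incompressible in $M$ (\cite{CG87}; see \cite[\S3]{ST06}). Each component of $F_i$ is therefore boundary-parallel, and hence a barrier. These components cut off disjoint regions of $X_i$, each containing a component of $\partial M$. So $F_i$ is connected.

Since $t$ differs on the two sides, $F_0$ and $F_1$ are parallel to different boundary components. If $F_0$ were parallel to $\partial_1M$, then $F_1$ would lie in the product region between them and would also be parallel to $\partial_1M$. Thus each $F_i$ is parallel to $\partial_iM$. This means that $F$ is a Heegaard surface for $M$ that separates the two boundary components.

The surface $G$ does not separate them. By Theorem~\ref{thm:distance}(ii), $F$ is obtained from $G$ using at least one boundary-stabilization. Hence $g(F)\geq(g+g')+g=n_0$. This contradiction proves the claim.

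Finally, cap off a Seifert surface $S\subset H$ with the core of the 2-handle. The result is a barrier of the same genus. Let the type of $S$ be the index of the boundary component that this barrier reaches. A compression of $S$ changes the barrier by one of the moves above, so it preserves the type. The barrier obtained from $R_i$ is parallel to $\partial_iM$. A barrier that reaches $\partial_1M$ has genus at least $g'$.
\end{proof}

\begin{lemma}\label{lem:exists}
The curve $K$ can be chosen so that $d(K,\D)>2n_0$ and so that $H_1(R_0)\to H_1(H)$ is injective with free cokernel.
\end{lemma}

\begin{proof}
Let $R$ be a surface of genus $g$ with one boundary component. Write $H$ as $R\times[0,1]$ with $g'-g$ 1-handles attached along $R\times\{1\}$. The curve $K_0=\partial R\times\{0\}$ satisfies the homological condition. So does its image under any element of the Torelli group of $\partial H$.

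The rest is Hempel's argument \cite[Theorem 2.7]{Hem01}. The Torelli group contains a pseudo-Anosov element $\varphi$ \cite{Thu88}. In the space of projective measured laminations, the closure of $\D$ is nowhere dense \cite{Mas86}, and every mapping class group orbit is dense \cite{FLP}. After conjugating $\varphi$, we may assume that its attracting lamination $\ell$ is not in the closure of $\D$.

Suppose that $d(\varphi^j(K_0),\D)\leq2n_0$ for all $j\geq0$. Choose a path of this length from each $\varphi^j(K_0)$ to $\D$, and pass to a subsequence along which all the vertices converge. The limit is a finite sequence of laminations that starts at $\ell$, ends in the closure of $\D$, and has consecutive terms with intersection number zero. As $\ell$ is filling and uniquely ergodic, every term equals $\ell$, which is a contradiction. So we may take $K=\varphi^j(K_0)$ for some $j$.
\end{proof}

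\subsection{Topological isotopy.}
Let $\Lambda=\Z[t^{\pm1}]$, and let $E_K$ be the exterior of $K$. We use the following case of a theorem of Conway and Powell.

\begin{theorem}[{\cite[Theorem 1.3]{CP23}}]\label{thm:cp}
Let $\Sigma_0,\Sigma_1\subset B^4$ be surfaces of equal genus with boundary $K$, whose exteriors $X_0,X_1$ have infinite cyclic fundamental group. Suppose that there is an isometry $f$ between the $\Lambda$-valued intersection forms of $X_0$ and $X_1$ such that the induced map $\partial f\colon H_1(\partial X_0;\Lambda)\to H_1(\partial X_1;\Lambda)$ is the identity on the summand $H_1(E_K;\Lambda)$. Then $\Sigma_0$ and $\Sigma_1$ are topologically isotopic rel.\ boundary.
\end{theorem}

Here $\partial f$ is induced by $(f^*)^{-1}$, once $H_2(X_i;\Lambda)^*$ is identified with $H_2(X_i,\partial X_i;\Lambda)$.

\begin{lemma}\label{lem:top}
Let $\Sigma_0$ and $\Sigma_1$ be Seifert surfaces for $K$ with disjoint interiors, and suppose that they cobound a region $W\subset S^3$ with $H_*(W,\Sigma_0)=0$. Then they are topologically isotopic rel.\ boundary in $B^4$.
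\end{lemma}

\begin{proof}
By duality, $H_*(W,\Sigma_1)=0$ as well. Thicken $K\subset\partial W$ to an annulus, and embed $W$ in $S^3\times[0,1]$ as the graph of a function, with boundary
\[
(\Sigma_0\times\{0\})\cup(K\times[0,1])\cup(\Sigma_1\times\{1\}).
\]
Push $W$ into $B^4\times[0,1]$, fixing $K\times[0,1]$, and let $Y$ be its exterior. Then $\partial Y=X_0\cup V\cup X_1$, where $X_i$ is the exterior of $\Sigma_i$ and $V=(E_K\times[0,1])\cup(W\times S^1)$.

Cutting $Y$ along the trace of the push leaves a ball. So the infinite cyclic cover of $Y$ is a chain of balls glued along copies of $W\times I$. The Mayer--Vietoris sequence gives $H_{j+1}(Y;\Lambda)\cong\widetilde H_j(W)\otimes\Lambda$ for $j\geq0$. The same holds for $X_i$ with $\Sigma_i$ in place of $W$, compatibly with the inclusions. Hence $X_i\subset Y$ induces isomorphisms on $\Lambda$-homology. So does $\partial X_i\subset V$, by the Mayer--Vietoris sequence for the given decomposition of $V$. We obtain isomorphisms
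\begin{gather*}
H_2(X_0;\Lambda)\cong H_2(Y;\Lambda)\cong H_2(X_1;\Lambda),\\
H_2(X_0,\partial X_0;\Lambda)\cong H_2(Y,V;\Lambda)\cong H_2(X_1,\partial X_1;\Lambda).
\end{gather*}
They preserve the intersection pairing between absolute and relative classes, because homologies in the cover of $Y$ intersect in 1-manifolds. Thus the first is an isometry $f$ and the second is $(f^*)^{-1}$. It follows that $\partial f$ is the composite
\[
H_1(\partial X_0;\Lambda)\cong H_1(V;\Lambda)\cong H_1(\partial X_1;\Lambda),
\]
which is the identity on $H_1(E_K;\Lambda)$. Now apply Theorem~\ref{thm:cp}.
\end{proof}

\subsection{The sharp examples.}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $g'=g$ for part (1) and $g'=g+1$ for part (2). Choose $K$ by Lemma~\ref{lem:exists}, and let $\tau=(\tau_1\cdots\tau_k)^N$ with $N\geq N_0$, where $k=g+g'$.

\smallskip
\emph{The knots.} Fix a basis of $H_1(R_0)$, and let the vector $v_i\in\Z^{2g}$ record its intersection numbers with $D_i$. If $U$ is the Seifert matrix of $R_0$, then the Seifert matrix of $\tau(R_0)$ is
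\[
U_N=U+N\sum_iv_iv_i^T.
\]
Since $H_1(R_0)\to H_1(H)$ is injective, $\sum_iv_iv_i^T$ is positive definite. So $\det U_N$ is a polynomial of degree $2g$ in $N$. For large $N$, the Alexander polynomial of $\tau(K)$ therefore has degree $2g$, and its leading coefficient grows with $N$. The knots $\tau(K)$ thus have genus $g$ and represent infinitely many knot types.

\smallskip
\emph{The surfaces.} The group $H_*(H,R_0)$ is free of rank $g'-g$ and concentrated in degree one. Represent a basis by disjoint arcs in $H$ with endpoints on $R_0$, and let $R_0'$ be obtained by tubing $R_0$ along them. In part (1) there are no arcs, and $R_0'=R_0$. Set
\[
\Sigma_0=\tau(R_0'),\qquad\Sigma_1=\tau(R_1).
\]
Both are Seifert surfaces of genus $g'$ for $\tau(K)$. By excision, the region $W\subset H$ between them satisfies $H_*(W,\Sigma_0)=0$. So they are topologically isotopic rel.\ boundary by Lemma~\ref{lem:top}. By Theorem~\ref{thm:upper}, their stabilization distance is at most $2g$.

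\smallskip
\emph{The obstruction.} Using the types of Proposition~\ref{prop:type}, define $\mu\colon\Sk\to\F[h]/(h^{2g})$ by
\[
\mu\langle S\rangle=\begin{cases}h^{g(S)-g'}&\text{if $g(S)<n_0$ and $S$ has type $1$,}\\0&\text{otherwise.}\end{cases}
\]
We check that $\mu$ respects the relation given by a compression $S'$ of $S$. If $g(S)<n_0$, then $S$ and $S'$ have the same type, and the relation holds. If $g(S)\geq n_0$, then $\mu\langle S\rangle=0$. In that case $h^{g(S)-g(S')}\mu\langle S'\rangle$ is either zero or $h^{g(S)-g'}$, and the latter also vanishes because $g(S)-g'\geq2g$.

Composing with the map $\Theta$ of Theorem~\ref{thm:split} gives an $\F[h]$-linear map
\[
\mu\Theta\colon\BN^0(\tau(K))\to\F[h]/(h^{2g}),\qquad\mu\Theta[\Sigma_0]=0,\qquad\mu\Theta[\Sigma_1]=1.
\]
For $j<2g$ we have $h^j\neq0$ in the target, so $h^j[\Sigma_0]\neq h^j[\Sigma_1]$. The surfaces therefore remain smoothly distinct rel.\ boundary after $j$ stabilizations. This proves (1).

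In part (2), $\Sigma_0$ is itself a stabilization of $\tau(R_0)$, by Lemma~\ref{lem:tube}. Suppose that some diffeomorphism of $B^4$ carries the $j$-fold stabilization of $\Sigma_0$ to that of $\Sigma_1$. Then the latter is a $(j+1)$-fold stabilization of some surface in $B^4$, so $h^j[\Sigma_1]$ is divisible by $h^{j+1}$. Applying $\mu\Theta$ shows that $h^j$ is divisible by $h^{j+1}$ in $\F[h]/(h^{2g})$. This forces $j\geq2g$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:classify} concerns only the Seifert surfaces that lie in $H$, and the knot $\tau(K)$ may bound others. Our methods also leave two related questions open. One is whether a knot can bound infinitely many Seifert surfaces of a fixed genus that are distinct rel.\ boundary in $B^4$, as certain links do \cite{HKMPS}. The other is whether the union of two Seifert surfaces, pushed into opposite hemispheres of $S^4$, is always smoothly unknotted \cite{KMY24}.
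\end{remark}

\end{document}
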